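\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=(\roman*),font=\normalfont}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

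\title{The Gibbs measure of a long directed polymer in high dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Derrida and Spohn proposed the branching random walk as the infinite-dimensional limit of directed polymers. Mean-field theory sends the dimension to infinity before the length, and so does not reach the KPZ regime. We treat all orders of limits for a closed polymer in a harmonic trap, in a Gaussian environment with finite range. When the length and the dimension tend to infinity, at arbitrary relative speed and arbitrary temperatures, the model is governed by one number $\theta\in(0,1]$, read from the mean square displacement. The partition function is asymptotically $\theta$-stable, the Gibbs measure is a Poisson--Dirichlet mixture of independent Ornstein--Uhlenbeck paths, and the overlap is $0$ or $1$. In particular, the free energy has Gumbel fluctuations whenever its variance diverges. In every fixed dimension, we also prove the KPZ scaling relation up to universal constants and rule out a central limit theorem.
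\end{abstract}

\section{Introduction and main results}

\subsection{Definitions and assumptions}

A directed polymer is a random path which is rewarded for visiting the favourable regions of a random environment. Our polymer is a closed path $\gamma=(\gamma_i)_{i\in\Z/n\Z}$ in $\R^d$, where $n\geq3$ and $d\geq1$. Its coordinates are denoted by $\gamma^1,\dots,\gamma^d$. Without disorder, its law is the Gaussian probability measure
\[
P(\dd\gamma)\propto\exp\Bigl(-\frac12\sum_i|\gamma_{i+1}-\gamma_i|^2-\frac1{2n^2}\sum_i|\gamma_i|^2\Bigr)\dd\gamma .
\]
The second sum is a harmonic trap, which acts at the scale of the whole polymer. The environment consists of i.i.d.\ centred stationary Gaussian fields $V_i$ on $\R^d$ with continuous paths. We assume throughout that their covariance function $Q$ satisfies, for some $\ell>0$,
\begin{equation}\label{hyp}
Q\text{ is radial},\qquad Q(0)=1,\qquad Q(x)=0\ \text{ for }|x|\geq\ell .
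\end{equation}
For $\beta\geq0$, we set $H(\gamma)=\beta\sum_iV_i(\gamma_i)$ and $\cZ(\dd\gamma)=\e^{H(\gamma)}P(\dd\gamma)$. The total mass $Z$ of $\cZ$ is the \emph{partition function} and $\nu=\cZ/Z$ is the \emph{Gibbs measure}. This is a version of the periodic massive \emph{elastic polymer} of M\'ezard and Parisi \cite{MP}, see also \cite{BK}.

Derrida and Spohn \cite{DS} replaced space by a tree in order to describe the limit $d\to\infty$. The Gibbs measure on the tree is now understood below, at and near the critical temperature; see Pain \cite{Pain} and the references there. In $\R^d$, the replica method predicts the same one-step replica symmetry breaking for $d=\infty$ and short-range disorder \cite{MP,BMP}. Ben Arous and Kivimae \cite{BK} recently confirmed this for the averaged overlap distribution, for exponential and rapidly decaying power-law covariances. They take $d\to\infty$ before $n\to\infty$, and the polymer is then diffusive. At fixed $d$ and low temperature, on the contrary, simulations indicate that the polymer is superdiffusive and that the fluctuations of $\log Z$ grow like a power of $n$ (see \cite{HT}). This is the KPZ regime. It has no counterpart on the tree, where these fluctuations are tight. We show that the structure found by Derrida and Spohn nevertheless holds at all lengths, with a renormalized temperature.

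We define two deterministic numbers $\theta$ and $z>0$ by
\begin{equation}\label{deftheta}
\theta=\frac{P(|\gamma_0|^2)}{\E\,\nu(|\gamma_0|^2)}
\qquad\text{and}\qquad
\E\bigl[\e^{-Z/z}\bigr]=\e^{-1}.
\end{equation}
We shall see that $0<\theta\leq1$. Our limit theorems hold along any sequence of parameters $(n,d,\beta,Q)$ such that
\begin{equation}\label{regime}
n\to\infty,\qquad d\to\infty,\qquad \ell/\sqrt n\to0,\qquad\theta\to\alpha\in[0,1].
\end{equation}
No relation between $n$, $d$ and $\beta$ is assumed, and the last condition can always be obtained by extraction. The results are therefore uniform in the temperature, and they cover the case where $n$ is sent to infinity first.

\subsection{The partition function}

On the tree, normalized so that the critical inverse temperature is $1$, the rescaled partition function converges to a multiple of the limit $D_\infty$ of the derivative martingale when $\beta=1$ (A\"{\i}d\'ekon and Shi \cite{AS}) and when $\beta\to1$ (Pain \cite{Pain}). When $\beta>1$, its limit is $1/\beta$-stable given $D_\infty$ (Madaule \cite{Mad}; Barral, Rhodes and Vargas \cite{BRV}). For polymers in $\R^d$, Bouchaud and M\'ezard \cite{BM} related one-step replica symmetry breaking to Gumbel statistics, and Halpin-Healy and Takeuchi \cite{HT} discuss whether the KPZ distributions approach the Gumbel law as $d\to\infty$. In our first theorem, $\theta$ plays the role of $1/\beta$.

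\begin{thm}\label{thmZ}
Assume \eqref{hyp} and \eqref{regime}.
\begin{enumerate}
\item If $\alpha=1$, then $Z/z\to1$ in probability.
\item If $0<\alpha<1$, then $Z/z$ converges in law to the positive stable variable with Laplace transform $\lambda\mapsto\exp(-\lambda^\alpha)$.
\item If $\alpha=0$, then $\P(\theta\log(Z/z)\leq y)\to\exp(-\e^{-y})$ for all $y\in\R$.
\end{enumerate}
Moreover, in all cases,
\begin{equation}\label{amplitude}
\theta^2\Var(\log Z)\longrightarrow\frac{\pi^2}6(1-\alpha^2).
\end{equation}
\end{thm}

By \eqref{amplitude}, case (iii) occurs exactly when $\Var(\log Z)\to\infty$. If $\log Z$ fluctuates at scale $n^\chi$ and $\gamma_0^1$ at scale $n^\xi$, then \eqref{amplitude} is the KPZ relation $\chi=2\xi-1$ with an exact amplitude.

Chatterjee \cite{Cha} proved this relation between exponents in first-passage percolation, assuming that they exist. For ground states of harmonic models with fixed ends, Dembin, Elboim, Hadas and Peled \cite{DEHP} obtained unconditional inequalities, in which all the scales near the ends contribute. For the closed polymer we have the following statement, valid in every dimension.

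\begin{thm}\label{thmall}
Set $\Sigma=(1+\Var\log Z)^{1/2}$ and $\omega=n^{-1}\E\,\nu(\max_i|\gamma_i^1|^2)$. There are universal constants $c,C>0$ such that, for all $n,d,\beta$ and all $Q$ satisfying \eqref{hyp} with $\ell\leq\sqrt n$, we have $c\,\omega\leq\Sigma\leq C\omega$ and, for $y\geq0$,
\[
\P(\log Z-\E\log Z\geq y\Sigma)\leq C\e^{-cy},\qquad
\P(\log Z-\E\log Z\leq-y\Sigma)\leq C\e^{-cy^{5/2}}.
\]
In particular, if $\Var(\log Z)\to\infty$, no subsequential limit of the standardized free energy is Gaussian.
\end{thm}

\subsection{Trajectories under the Gibbs measure}

On the tree, the rescaled energy profile of a path drawn from the Gibbs measure has a deterministic limit law at criticality (Madaule \cite{Mad2}) and near criticality (Pain \cite{Pain}). At low temperature, the limit is a Poisson--Dirichlet mixture of independent Brownian excursions (Chen, Madaule and Mallein \cite{CMM}). We obtain a similar description for the spatial trajectory.

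Let $\T=\R/\Z$ and define $X_t=\sqrt{\theta/n}\,\gamma_{nt}$ for $t\in\T$, with linear interpolation. Fix $k\geq1$ and let $\mu$ be the law of $(X^1,\dots,X^k)$ under $\nu$. It is a random probability measure on $\mathcal C(\T,\R^k)$. Let $B$ be the periodic Ornstein--Uhlenbeck process, whose coordinates are independent centred Gaussian processes with covariance
\[
K(t-s)=\frac{\cosh(|t-s|-1/2)}{2\sinh(1/2)},\qquad s,t\in[0,1],
\]
and let $B_1,B_2,\dots$ be independent copies of $B$. By a \emph{linear form} we mean a finite linear combination of the values $X^l_t$.

\begin{thm}\label{thmmu}
Assume \eqref{hyp} and \eqref{regime}. The following convergences hold for the weak topology.
\begin{enumerate}
\item If $\alpha=1$, then $\mu$ converges in probability to the law of $B$.
\item If $0<\alpha<1$, then $\mu$ converges in law to $\sum_ip_i\delta_{B_i}$, where $(p_i)$ is independent of $(B_i)$ and has the Poisson--Dirichlet distribution with parameter $(\alpha,0)$.
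\item If $\alpha=0$, then $\mu$ converges in law to $\delta_B$. Moreover, jointly for any finite family of linear forms $L$,
\begin{equation}\label{landscape}
\theta\log\mu\bigl(\e^{L/\theta}\bigr)\longrightarrow\max_i\bigl(\xi_i+L(B_i)\bigr)-\max_i\xi_i\qquad\text{in law},
\end{equation}
where $(\xi_i)$ is a Poisson process with intensity $\e^{-y}\dd y$, independent of $(B_i)$.
\end{enumerate}
\end{thm}

In case (iii) a single valley carries the mass. The convergence \eqref{landscape} shows the competing valleys, which are revealed by pulling on the polymer. This is the type of landscape predicted by Bouchaud, M\'ezard and Parisi \cite{BMP} for Burgers turbulence in infinite dimension.

\subsection{Overlap under the Gibbs measure}

Derrida and Spohn predicted that two paths drawn from the Gibbs measure on the tree have overlap $0$ or $1$; see Mallein \cite{Mal} for a proof at low temperature and \cite{Pain} near criticality. Here the overlap is defined by
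\[
q(\gamma,\gamma')=\frac{\sum_i\gamma_i\cdot\gamma'_i}{n\,\E\,\nu(|\gamma_0|^2)}.
\]
We set $\pi_\alpha=\sum_ip_i^2$ for $0<\alpha<1$, and $\pi_0=1$, $\pi_1=0$.

\begin{cor}
Assume \eqref{hyp} and \eqref{regime}. The distribution of $q$ under $\nu^{\otimes2}$ converges in law to $(1-\pi_\alpha)\delta_0+\pi_\alpha\delta_1$.
\end{cor}

\begin{proof}
Write $q=d^{-1}\sum_{l\leq d}q_l$, where $q_l$ involves only the $l$th coordinates. Under $\E\nu^{\otimes2}$ the $q_l$ are exchangeable, and their second moments are bounded by Lemma \ref{lemmoments} and Corollary \ref{corflat} below. Hence $q-k^{-1}\sum_{l\leq k}q_l$ has second moment at most $C/k$. We apply Theorem \ref{thmmu} to the first $k$ coordinates and let $k\to\infty$. The result follows because $(kK(0))^{-1}\int_\T B_i\cdot B_j\to\1_{i=j}$ a.s.
\end{proof}

\subsection{Comments on the results}

All three cases occur. For fixed $n$, $d$ and $Q$, the number $\theta$ is continuous in $\beta$, equals $1$ at $\beta=0$, and tends to $0$ as $\beta\to\infty$. Moreover, a low temperature chosen independently of $n$ is enough to make $\alpha$ small (Remark \ref{remlow}). At fixed $d$ and fixed low temperature, one expects $\theta=n^{-\chi+o(1)}$. A polymer of increasing length would then run through the Poisson--Dirichlet laws as if it were being cooled, and end in case (iii). The factor $D_\infty$ is absent because it comes from the neighbourhood of the root, and a closed polymer has no root.

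Some assumption on the range is needed, since slowly decaying covariances lead to full replica symmetry breaking \cite{MP,BK}. Let us also say what is not proved here. We do not compute $\theta$, we give no rate of convergence, and we do not show that a limit law exists at fixed $d$. Polymers with a fixed end are not covered: Lemma \ref{lemgap} uses the invariance under rotations of time, and a fixed end may add a random shift to the Gumbel law, as it does on the tree.

\subsection{Organization of the paper}

Section \ref{secprel} collects the tools: shear invariance, log-concavity and a lemma on monotone functions. Theorem \ref{thmall} is proved in Section \ref{secall}. The two main steps follow.

In Section \ref{secflat}, we show that disorder multiplies the variances of all the macroscopic modes of the path by the same factor. The reason is that an exceptionally good path has no close competitor in some time window, by the Loomis--Whitney inequality, and therefore in every window, by log-concavity.

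In Section \ref{secgumbel}, we cut space into cells during a short window, and compare a shear inside the window with a shear of the whole polymer. They give opposite inequalities for the mean number of cells above a given height. Since the variances agree, these inequalities force a Poisson process with exponential intensity. The idea of identifying an extremal process by its invariance under Gaussian displacements goes back to Liggett \cite{Lig}, Ruzmaikina and Aizenman \cite{RA}, and Biskup and Louidor \cite{BL}.

The letters $c,C$ denote positive constants which may change from line to line. We write $g$ for a standard normal variable and $\varphi$ for its density. Under \eqref{regime}, it suffices to prove each convergence along a subsequence of any given subsequence, so we extract freely.

\section{Preliminary results}\label{secprel}

We claim no novelty for the tools of this section, but we include their proofs.

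\subsection{Poisson representation and shear invariance}

Let $\T_n=(n^{-1}\Z)/\Z$. For a function $f$ on $\T_n$ with values in $\R$ or $\R^d$, we set
\[
\|f\|^2=n\sum_t|f_{t+1/n}-f_t|^2+\frac1n\sum_t|f_t|^2,
\]
and we write $\langle\cdot,\cdot\rangle$ for the scalar product. Then $|f_s-f_t|\leq|s-t|^{1/2}\|f\|$ and, for real $f$,
\[
f_t=\langle K_n(\cdot-t),f\rangle,\qquad\text{where}\quad K_n(t)=\sum_{-n/2<j\leq n/2}\frac{\cos(2\pi jt)}{1+4n^2\sin^2(\pi j/n)}.
\]
In particular $1\leq K_n(0)\leq C$, and $K_n\to K$ uniformly. A \emph{mode} is a real function $e$ with $\|e\|=1$. For a path $X$, we set $Y_e(X)=(\langle e,X^l\rangle)_{l\leq d}\in\R^d$. The mode $e_0=K_n/\sqrt{K_n(0)}$ measures the position at time $0$. For an arc $W\subset\T_n$, we write $|W|$ for its cardinality divided by $n$, and $\osc_Wf=\max_{s,t\in W}|f_s-f_t|$.

We shall use several scales. Given $\vartheta\in(0,1]$, we identify $\gamma$ with $X_t=\sqrt{\vartheta/n}\,\gamma_{nt}$, $t\in\T_n$. Then $P$ has density proportional to $\exp(-\|X\|^2/2\vartheta)$, and the range of the environment becomes $r=\ell\sqrt{\vartheta/n}$. Given the environment $V$, let $\Pi$ be a Poisson process of points $(h,X)$ with intensity $(z\vartheta)^{-1}\e^{-h/\vartheta}\dd h\,\cZ(\dd X)$. We call $h$ the \emph{height} of the point. For a function $\Psi$ of the path, we set $M_\Psi=\sup_\Pi(h+\Psi(X))$, so that
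\begin{equation}\label{laplace}
\P(M_\Psi\leq y\mid V)=\exp\bigl(-z^{-1}\cZ(\e^{(\Psi-y)/\vartheta})\bigr).
\end{equation}
Let $(M,X^*)$ be the highest point of $\Pi$. Given $V$, the path $X^*$ has law $\nu$. Moreover
\begin{equation}\label{MG}
M=\vartheta\log(Z/z)+\vartheta G,\qquad\P(M\leq0)=\e^{-1},
\end{equation}
where $G$ is a standard Gumbel variable independent of $V$.

For an arc $W$, let $\cG_W=\sigma(V_{nt},t\notin W)$. The finite range is used through the following fact.
\begin{itemize}
\item[(I)] Let $A_1,A_2,\dots\subset\R^d$ be at mutual distances at least $r$, and let $\Pi_j$ consist of the points whose path stays in $A_j$ during $W$. Then the $\Pi_j$ are independent given $\cG_W$.
\end{itemize}
The next lemma is the usual shear invariance (see for instance \cite{DEHP}).

\begin{lem}\label{lemshear}
For any deterministic path $w$, the point process
\[
\Pi^w=\bigl\{\bigl(h+\langle w,X\rangle-\|w\|^2/2,\;X-w\bigr):(h,X)\in\Pi\bigr\}
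\]
has the law of $\Pi$. If $w$ vanishes outside $W$, this also holds conditionally on $\cG_W$.
\end{lem}

\begin{proof}
Completing the square shows that $\Pi^w$ is the process associated with $H(\cdot+w)$ instead of $H$. We conclude because the $V_i$ are independent and stationary.
\end{proof}

\subsection{Log-concavity}

For a Borel set $\cA$ of paths, the \emph{gap} $\Delta_\cA$ is the infimum of $M-h$ over the points $(h,X)\neq(M,X^*)$ of $\Pi$ such that $X-X^*\in\cA$. It is a.s.\ positive.

\begin{lem}\label{lemlogconcave}
The path $X^*$ has a log-concave density. For any $\cA$, the function $(y,s)\mapsto\P(M>y,\Delta_\cA>s)$ is log-concave on $\R\times\R_+$.
\end{lem}

\begin{proof}
By scaling, we may take $\vartheta=1$. The intensity of $\Pi$ is then $b\exp(-h-\|X\|^2/2+H(X))$ for some constant $b$. Apply the Mecke formula to the highest point $(h,X)$, write the other paths as $X+\eta$, and use that $H(X+\cdot)$ has the law of $H$. We find that, on the event $\{\Delta_\cA>s\}$, the density of $(M,X^*)$ at $(h,X)$ is $\phi(h+\|X\|^2/2,X,s)$, where
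\[
\phi(v,X,s)=b\,\E\exp\Bigl(-v+H(0)-b\int\e^{-v-\langle X,\eta\rangle-\|\eta\|^2/2+H(\eta)+s\1_\cA(\eta)}\dd\eta\Bigr).
\]
The expression in parentheses is jointly concave in $(v,X,s,H)$. Replace $H$ by its projection $H_J$ on the first $J$ vectors of an orthonormal basis of the Gaussian space. The resulting function $\phi_J$ is log-concave, because marginals of log-concave functions are log-concave (Pr\'ekopa \cite{Pre}). Since $\e^{H_J(\eta)}\to\e^{H(\eta)}$ in $L^1$, with a bound uniform in $\eta$, we have $\phi_J\to\phi$ pointwise. So $\phi$ is log-concave. Both claims follow from Pr\'ekopa's theorem, since the set $\{(v,X,y):v-\|X\|^2/2>y\}$ is convex.
\end{proof}

For a mode $e$, we set
\[
p(e)=\frac{\E|Y_e(X^*)|^2}{\vartheta d}\qquad\text{and}\qquad\theta_*=\frac1{\max_ep(e)}.
\]
These numbers do not depend on $\vartheta$, and $p(e)$ is finite by log-concavity. Note that $p(e_0)=1/\theta$. With $\vartheta=1$, Lemma \ref{lemshear} gives $\E\log\nu(\e^{u\langle e,X^1\rangle})=u^2/2$. Hence $\E\exp(u\langle e,X^{*,1}\rangle)\geq\e^{u^2/2}$, and an expansion at $u=0$ gives $p(e)\geq1$. Thus $0<\theta_*\leq\theta\leq1$.

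\begin{lem}\label{lemmoments}
Take $\vartheta=\theta_*$ and set $\kappa(e)=\theta_*p(e)\leq1$.
\begin{enumerate}
\item For every mode $e$, we have $\E[(|Y_e(X^*)|^2/d-\kappa(e))^2]\leq5/d$.
\item Let $E\in\sigma(M)$ with $\P(E)\geq1/d$. For every mode $e$, arc $W$ and $\lambda>0$,
\[
\E\bigl[\langle e,X^{*,1}\rangle^4\bigm|E\bigr]\leq36,\qquad\P\bigl(\osc_WX^{*,1}>\lambda\bigm|E\bigr)\leq C|W|^2\lambda^{-4}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
The vector $Y=Y_e(X^*)$ has a density $f(|\cdot|)$, with $f$ log-concave on $\R_+$. For such $f$, the function $a\mapsto\Gamma(a)^{-1}\int_0^\infty x^{a-1}f(x)\dd x$ is log-concave (Borell \cite{Bor}). Therefore
\[
\frac{\E|Y|^4}{(\E|Y|^2)^2}\leq\frac{(d+2)(d+3)}{d(d+1)}\leq1+\frac5d,
\]
which gives (i). Given $M$, the law of $X^*$ is invariant under the orthogonal group of $\R^d$. So
\[
\E[\langle e,X^{*,1}\rangle^4\1_E]\leq3\,\E[(|Y|^2/d)^2\1_E]\leq6\P(E)+30/d .
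\]
In particular $\E[|X_s^{*,1}-X_t^{*,1}|^4\mid E]\leq36|s-t|^2$. The last bound follows by the maximal inequality \cite[Theorem 10.2]{Bil}.
\end{proof}

We shall combine (i) with an elementary fact.
\begin{itemize}
\item[(S)] If $\sigma$ is uniform on the unit sphere of $\R^k$, $k\to\infty$ and $|x|/\sqrt k\to1$, then the density of $\sigma\cdot x$ converges locally uniformly to $\varphi$.
\end{itemize}

\subsection{A lemma on monotone functions}

\begin{lem}\label{lemsuper}
Let $f\colon\R\to[0,\infty]$ be nonincreasing and not identically infinite. Assume that
\begin{equation}\label{super}
f(y)\geq\E f(y+u^2/2-ug)\quad\text{for all rational }u>0\text{ and a.e.\ }y.
\end{equation}
Then $f$ is finite and $t\mapsto f(-\log t)$ is concave on $(0,\infty)$. In particular, $f$ is continuous and $y\mapsto\e^yf(y)$ is nondecreasing.
\end{lem}

\begin{proof}
If $f$ were infinite on a half-line, \eqref{super} would make it infinite everywhere. Inequality \eqref{super} is preserved by mollification, so we may assume that $f$ is smooth. Restricting the expectation to $|g|\leq u^{-1/2}$ and letting $u\to0$, we get $f''+f'\leq0$, which is the concavity. Finally, if $\psi\geq0$ is concave on $(0,\infty)$, then $\psi(t)/t$ is nonincreasing.
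\end{proof}

\section{Fluctuations in arbitrary dimension}\label{secall}

We compare the polymer with independent translates of itself, as in Dekking and Host \cite{DH} and in \cite{DEHP}. The use of Ehrhard's inequality for lower tails is taken from Paouris and Valettas \cite{PV}.

\begin{proof}[Proof of Theorem \ref{thmall}]
We have $\omega\geq K_n(0)p(e_0)\geq1$. Take $\vartheta=1/\omega$, so that $r\leq1$. Let $M'$ be the greatest height among the points of $\Pi$ with $\max_t|X^1_t|\leq10$. By Markov's inequality, $\P(M'\neq M)\leq1/100$.

Let $w_j$ be the constant path $(30j,0,\dots,0)$, and define $M'_j$ from $\Pi^{w_j}$ as $M'$ is defined from $\Pi$. By Lemma \ref{lemshear} and (I) with $W=\T_n$, the $M'_j$ are independent copies of $M'$. For $j\geq1$, the paths involved in $M'_j$ satisfy $\langle w_j,X\rangle-\|w_j\|^2/2\leq750j^2$. Hence, for $J\geq1$,
\begin{equation}\label{DH}
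\P(M\leq y-750J^2)\leq\P(M'\leq y)^J.
\end{equation}
Choose $y$ such that $\P(M>y)=1/20$, and $J$ such that $0.96^J\leq1/20$. Then $\P(M\leq y-750J^2)\leq1/20$. Since $\P(M\leq0)=\e^{-1}$, we get $\P(|M|>C)\leq1/10$. The tail of $M$ is log-concave by Lemma \ref{lemlogconcave}, so
\begin{equation}\label{uppertail}
\P(M>y)\leq C\e^{-cy},\qquad y\geq0.
\end{equation}

As in \eqref{MG}, we can write $M'=F'+\vartheta G'$, where $G'$ is Gumbel and $F'$ is a convex function of the Gaussian environment. We have $\P(|F'|\geq C)\leq1/4$. By Ehrhard's inequality \cite{Ehr}, $y\mapsto\Phi^{-1}(\P(F'\leq y))$ is concave, where $\Phi$ is the normal distribution function. It follows that $\P(F'\leq-y)\leq C\e^{-cy^2}$ for $y\geq0$, and the same holds for $M'$. Applying \eqref{DH} at level $-y/2$ with $J=\lfloor\sqrt{y/1500}\rfloor$, we obtain
\begin{equation}\label{lowertail}
\P(M\leq-y)\leq C\e^{-cy^{5/2}},\qquad y\geq0.
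\end{equation}
In particular $\Var M\leq C$, so $\Sigma\leq C\omega$ by \eqref{MG}.

Now take $\vartheta=\theta_*$. Lemma \ref{lemmoments} gives $\omega\leq C/\theta_*$. Let $e$ be a mode with $\kappa(e)=1$ and let $Y=\langle e,X^{*,1}\rangle$. This variable is symmetric, with $\E Y^2=1$ and $\E Y^4\leq36$, so $\P(Y>1/2)\geq c$. For $w=(e/2,0,\dots,0)$, the top height of $\Pi^w$ has the law of $M$ and is at least $M+Y/2-1/8$. It exceeds $M+1/8$ with probability at least $c$. Hence $\Var M\geq c$, that is, $1/\theta_*\leq C\Sigma$.

Thus $\Sigma$, $\omega$ and $1/\theta_*$ are comparable, and \eqref{uppertail} and \eqref{lowertail} also hold for $\vartheta=\theta_*$. The tail bounds for $\log Z$ follow from \eqref{MG}, because $G$ is independent of $Z$ and takes each sign with probability at least $\e^{-1}$. Finally, if $\Var(\log Z)\to\infty$, any limit of the standardized free energy has variance $1$ and inherits the lower tail bound. It is therefore not Gaussian.
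\end{proof}

\section{The variance of the macroscopic modes}\label{secflat}

In this section we assume \eqref{regime} and take $\vartheta=\theta_*$, so that $r\to0$. A sequence of modes is \emph{macroscopic} if $\langle e,f\rangle=\sum_{a\leq a_0}c_af_{t_a}$, where $a_0$ and $\sum_a|c_a|$ stay bounded.

\begin{prop}\label{propflat}
For every macroscopic sequence of modes, $\kappa(e)\to1$.
\end{prop}

\begin{cor}\label{corflat}
We have $\theta/\theta_*\to1$. The finite-dimensional marginals of $X^*$ converge to those of $B$, and are asymptotically independent of $M$.
\end{cor}

\begin{proof}
The first claim is the case $e=e_0$. By the proposition, Lemma \ref{lemmoments} (i) and polarization, $X^*_s\cdot X^*_t/d-K(s-t)\to0$ in probability. The law of $(M,X^*)$ is unchanged if an independent uniform rotation of $\R^d$ is applied to $X^*$. Given $(M,X^*)$, finitely many coordinates of the rotated path at finitely many times are then asymptotically Gaussian, with the covariance of $B$.
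\end{proof}

By Section \ref{secall}, $M$ is tight. We assume that it converges in law, and we write $S(y)$ for the probability that the limit exceeds $y$. Let $e$ be a mode with $\kappa(e)=1$. By Lemma \ref{lemshear}, $M$ stochastically dominates $M+u\langle e,X^{*,1}\rangle-u^2/2$. By rotation invariance, Lemma \ref{lemmoments} (i) and (S), the variable $\langle e,X^{*,1}\rangle$ is asymptotically standard normal and independent of $M$. So $S$ satisfies \eqref{super}. By Lemma \ref{lemsuper}, $S$ is continuous and positive, and
\begin{equation}\label{hazard}
S(y-s)\leq\e^sS(y),\qquad y\in\R,\ s\geq0.
\end{equation}

\subsection{High paths have no close competitor}

For $\eps>0$ and an arc $W$, let $\Delta_W$ be the gap associated with $\cA=\{\eta:|\eta^1_t|>\eps\text{ for all }t\in W\}$. It is nondecreasing in $W$.

\begin{lem}\label{lemgap}
Let $\eps>0$, and let $J$ be a large enough integer, depending on $\eps$. If $W$ is an arc with $\lceil n/J\rceil$ sites, then for every $s_0>0$,
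\[
\lim_{y\to\infty}\limsup\ \P(\Delta_W\leq s_0\mid M>y)=0,
\]
where the upper limit is taken along the sequence of parameters.
\end{lem}

\begin{proof}
Partition $\T_n$ into arcs $W_1,\dots,W_J$ with at most $\lceil n/J\rceil$ sites each, and write $\cG_i=\cG_{W_i}$. Let $O$ be the event that $\osc_{W_i}X^{*,1}\leq\eps/4$ for all $i$. By Lemma \ref{lemmoments} (ii), for $J$ large and every fixed $y$, we eventually have
\begin{equation}\label{gap1}
\P(O^c\mid M>y)\leq CJ^{-1}\eps^{-4}\leq1/4 .
\end{equation}

Fix $s>s_0$, set $\delta=1/(24J)$, and let $D_i=\{\P(M>y-s\mid\cG_i)>\delta\}$. This event does not depend on the environment in $W_i$. The Loomis--Whitney inequality for product probability measures (see Finner \cite{Fin}) and Markov's inequality give
\[
\P\Bigl(\bigcap_iD_i\Bigr)\leq\prod_i\P(D_i)^{1/(J-1)}\leq\bigl(\delta^{-1}\P(M>y-s)\bigr)^{J/(J-1)}.
\]
By \eqref{hazard}, if $y$ is large enough, we eventually have
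\begin{equation}\label{gap2}
\P\Bigl(\bigcap_iD_i\Bigm|M>y\Bigr)\leq1/4 .
\end{equation}

Fix $i$ and set $I_j=[j\eps/4,(j+2)\eps/4]$ for $j\in\Z$. Let $E_j$ be the event that, for some point higher than $y$, the coordinate $X^1$ stays in $I_j$ during $W_i$. Let $E'_j$ be the event that, for some point higher than $y-s$, it stays at distance at least $\eps/2$ from $I_j$ during $W_i$. Then
\[
\{M>y,\ \Delta_{W_i}\leq s\}\cap O\subset\bigcup_j(E_j\cap E'_j).
\]
Once $r<\eps/4$, property (I) shows that $E_j$ and $E_j'$ are independent given $\cG_i$. So are the events $E_j$, when $j$ runs through a residue class modulo $3$. On $D_i^c$, we thus have $\P(E'_j\mid\cG_i)\leq\delta$ and
\[
\sum_j\P(E_j\mid\cG_i)\leq-3\log\P(M\leq y\mid\cG_i)\leq6\,\P(M>y\mid\cG_i).
\]
Consequently
\begin{equation}\label{gap3}
\P\bigl(\{\Delta_{W_i}\leq s\}\cap O\cap D_i^c\bigm|M>y\bigr)\leq6\delta=1/(4J).
\end{equation}

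By \eqref{gap1}, \eqref{gap2} and \eqref{gap3}, given $M>y$, some $\Delta_{W_i}$ exceeds $s$ with probability at least $1/4$. Each $W_i$ is contained in a translate of $W$, and the model is invariant under rotations of $\T_n$. Hence $\P(\Delta_W>s\mid M>y)\geq1/(4J)$. As a function of $s$, this conditional probability equals $1$ at $0$ and is log-concave, by Lemma \ref{lemlogconcave}. Therefore
\[
\P(\Delta_W>s_0\mid M>y)\geq(4J)^{-s_0/s}.
\]
Since $s$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{propflat}}

Assume for contradiction that $\kappa(e)\to\kappa<1$. Write $Y(X)=\langle e,X^1\rangle=\sum_{a\leq a_0}c_aX^1_{t_a}$, and fix $\eps>0$ such that $3\eps\sum_a|c_a|\leq1$. As above, $Y(X^*)$ converges in law to $\sqrt\kappa\,g$ and is asymptotically independent of $M$. We shall choose constants $u$, $A$, $J$ and $y$, in this order.

Let $w=(ue,0,\dots,0)$. Let $\widehat M$ be the maximum of $h+uY(X)-u^2/2$ over $\Pi$, attained at the path $\widehat X$. Thus $(\widehat M,\widehat X-w)$ is the highest point of $\Pi^w$. By Lemma \ref{lemshear}, the event
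\[
E=\{\widehat M>y,\ |Y(\widehat X)-u|\leq1\}
\]
satisfies $\liminf\P(E)\geq S(y)/2$. On $E$ we have $M>y':=y-u^2/2-u$, and $S(y')\leq\e^{u^2/2+u}S(y)$ by \eqref{hazard}. We cover $E$ by four events, each with probability at most $S(y)/10$ in the limit. This gives the contradiction.

\emph{First event: $M>y'$ and $Y(X^*)\geq u-2$.} Its limiting probability is at most
\[
S(y)\,\e^{u^2/2+u}\,\P(\sqrt\kappa\,g\geq u-2).
\]
Because $\kappa<1$, this is at most $S(y)/10$ for $u$ large.

\emph{Second event: $M>y'$ and $Y(X^*)<-A$.} The same bound holds for $A$ large, depending on $u$.

\emph{Third event.} Let $W_a$ be an arc with $\lceil n/J\rceil$ sites containing $t_a$. The third event is that $E$ holds and that $X^{*,1}$ or $\widehat X^1$ oscillates by more than $\eps$ on some $W_a$. We have $\osc_{W_a}w\leq u|W_a|^{1/2}\leq\eps/2$ for $J$ large. By Lemma \ref{lemmoments} (ii), applied to $\Pi$ and to $\Pi^w$, the limiting probability is at most $Ca_0J^{-2}\eps^{-4}S(y')$. We fix $J$ such that this is at most $S(y)/10$ for all $y$, and such that Lemma \ref{lemgap} applies.

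\emph{Fourth event: the rest of $E$.} Here $1<Y(\widehat X)-Y(X^*)\leq u+1+A$. Hence $|\widehat X^1_{t_a}-X^{*,1}_{t_a}|>3\eps$ for some $a$, and then $|\widehat X^1-X^{*,1}|>\eps$ throughout $W_a$. In $\Pi^w$, the image of $(M,X^*)$ has height
\[
M+uY(X^*)-u^2/2\geq\widehat M-u\bigl(Y(\widehat X)-Y(X^*)\bigr)\geq\widehat M-u(u+1+A).
\]
So $\widehat M>y$, and the gap $\Delta_{W_a}$ of $\Pi^w$ is at most $u(u+1+A)$. By Lemmas \ref{lemshear} and \ref{lemgap}, the limiting probability is at most $S(y)/10$ for $y$ large. \qed

\section{Convergence of the Gibbs measure}\label{secgumbel}

From now on we take $\vartheta=\theta$. By Corollary \ref{corflat}, this multiplies heights and paths by factors tending to $1$. The previous estimates therefore remain valid, with other constants.

\subsection{The main proposition and its consequences}

A sequence of functions $\Psi$ is \emph{admissible} if $\Psi=\max_{a\leq a_0}L_a$, where $a_0$ is fixed and each $L_a$ is an affine function of a fixed number of values $X^l_t$, with $l\leq k_0$ and $k_0$ fixed. The times and the coefficients may vary along the sequence, but they must converge. We write $\Psi(B)$ for the limiting function evaluated at $B$.

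\begin{prop}\label{propmain}
Assume \eqref{hyp} and \eqref{regime}. If $\Psi$ is admissible, then for all $y\in\R$,
\[
\P(M_\Psi\leq y)\longrightarrow\exp\bigl(-\e^{-y}\,\E\,\e^{\Psi(B)}\bigr).
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{thmZ} and \ref{thmmu}]
Taking $\Psi=0$, we see that $M$ converges to the Gumbel law. By \eqref{uppertail} and \eqref{lowertail}, $\Var M\to\pi^2/6$, and \eqref{MG} gives \eqref{amplitude}. By Lemma \ref{lemmoments} (ii), $\E\mu$ is tight, so the law of $\mu$ is tight.

Assume that $\alpha>0$. Let $\psi=\log\sum_a\lambda_a\e^{L_a}$, for finitely many linear forms $L_a$ and $\lambda_a>0$. This is a convex function of a vector $x$ of finitely many values of $X$, and $\psi(x)\leq b+b|x|_\infty$ for some $b>0$. Given $\eps,R>0$, choose a finite maximum of affine functions $\psi^-\leq\psi$ which is within $\eps$ of $\psi$ on $\{|x|_\infty\leq R+b\}$. Then
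\[
\psi\leq\psi^+:=\max\bigl(\psi^-+\eps,\ (b+1)|x|_\infty-R\bigr).
\]
Apply Proposition \ref{propmain} to $\theta\psi^\pm$, then let $R\to\infty$ and $\eps\to0$. By \eqref{laplace}, we get
\[
\E\exp\Bigl(-\sum_a\lambda_a\cZ(\e^{L_a})/z\Bigr)\longrightarrow\exp\Bigl(-\E\Bigl[\Bigl(\sum_a\lambda_a\e^{L_a(B)}\Bigr)^\alpha\Bigr]\Bigr).
\]
So the variables $\cZ(\e^L)/z$ converge jointly in law to the $\cZ_\infty(\e^L)$, where $\cZ_\infty$ is the following measure. For $\alpha=1$, it is the law of $B$. For $\alpha<1$, it is $\sum_i\zeta_i\delta_{B_i}$, where $(\zeta_i)$ is an independent Poisson process with intensity $\alpha\Gamma(1-\alpha)^{-1}x^{-1-\alpha}\dd x$. The case $L=0$ gives parts (i) and (ii) of Theorem \ref{thmZ}.

Since $\mu(\e^{2L})$ is tight, the integrals $\mu(\e^L)$ pass to the limit along any subsequence where $\mu$ converges in law. Countably many of them determine the limit, which is thus the normalization of $\cZ_\infty$. For $\alpha<1$, its ranked weights are Poisson--Dirichlet \cite{PY}. This proves parts (i) and (ii) of Theorem \ref{thmmu}.

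Assume now that $\alpha=0$. By \eqref{laplace}, the difference $M_L-\theta\log(\cZ(\e^{L/\theta})/z)$ is $\theta$ times a Gumbel variable, so it tends to $0$. Proposition \ref{propmain}, applied to $\max_a(L_a-y_a)$, shows that the $M_L$ converge jointly to the variables $\max_i(\xi_i+L(B_i))$. This gives part (iii) of Theorem \ref{thmZ} and \eqref{landscape}. Write $\Lambda(L)$ for the left-hand side of \eqref{landscape}. For $s,\eps>0$,
\[
\mu^{\otimes2}\bigl(L(X)-L(X')>\eps\bigr)\leq\exp\bigl((\Lambda(sL)+\Lambda(-sL)-s\eps)/\theta\bigr).
\]
The limit of $\Lambda(sL)+\Lambda(-sL)$ vanishes with a probability tending to $1$ as $s\to0$. Hence every limit of $\mu$ is a random Dirac mass. By Corollary \ref{corflat}, its location has the law of $B$.
\end{proof}

\begin{rem}\label{remlow}
The tail of $M$ is log-concave and converges to the Gumbel tail, so $\E\e^{sM}$ is eventually bounded for $0<s<1$. Hence $\log\E Z^{s\theta}\leq s\theta\,\E\log Z+C$. Jensen's inequality gives $\log\E Z^{s\theta}\geq(s\theta)^2\beta^2n/2$. So, if $\beta^2n\to\infty$, then
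\[
\alpha\leq\liminf\frac{\E\log Z}{\log\E Z}.
\]
For fixed $d$ and $Q$, this ratio is $O(\beta^{-1}\log\beta)$ as $\beta\to\infty$, uniformly in $n$. This follows from the usual bound on $\E Z^{1/\beta}$, obtained by splitting $\R^d$ into unit cubes.
\end{rem}

\subsection{Decomposition into cells and proof of Proposition \ref{propmain}}\label{seccells}

Fix an admissible $\Psi$; constants may now depend on it. We can write $L_a=\langle w_a,\cdot\rangle+b_a$ with $\|w_a\|$ bounded. By Lemma \ref{lemshear}, $M_\Psi$ is tight. We assume that it converges in law, we denote the limiting tail by $S_\Psi$, and we set
\[
c_\Psi=\sup_y\e^yS_\Psi(y)\in(0,\infty].
\]
For a deterministic path $w$, let $X[w]$ be the path of the point which maximizes $h+\Psi(X)+\langle w,X\rangle$. It is one of $a_0$ random paths, which are distributed as $X^*+w+w_a$, $a\leq a_0$.

\medskip\noindent\emph{The window.} For $\tau\in n^{-1}\Z\cap(0,1/4)$, let $W=[-\tau,\tau]$. Let $e_\tau$ be the normalized orthogonal projection of $K_n$ on the functions vanishing outside $(-\tau,\tau)$. Then $\langle e_\tau,f\rangle$ is a combination of $f_{-\tau}$, $f_0$ and $f_\tau$. If $\tau$ tends to a positive limit, the coefficients stay bounded, because the matrix of $K$ at three distinct points is invertible. So $\theta p(e_\tau)\to1$ by Proposition \ref{propflat}. By a diagonal argument, we can choose $\tau\to0$ so slowly that
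\[
\theta p(e_\tau)\to1,\qquad\tau\geq r^2,\qquad\tau\geq1/d .
\]

Set $k=\lfloor\tau^{-1/5}\rfloor$ and $d'=d-k_0-k$. We split the coordinates into three blocks, $X=(X^{(1)},X^{(2)},X^{(3)})$, of sizes $k_0$, $k$ and $d'$. The function $\Psi$ depends only on the first block. We set
\[
U(X)=Y_{e_0}(X^{(2)})=X^{(2)}_0/\sqrt{K_n(0)}\in\R^k,\qquad Y(X)=Y_{e_\tau}(X^{(3)})\in\R^{d'}.
\]
By Lemma \ref{lemmoments} (i) and rotation invariance, $|U(X^*)|/\sqrt k$ and $|Y(X^*)|/\sqrt{d'}$ tend to $1$ in probability. Choose $\delta\to0$ such that $\delta^2\sqrt k\to\infty$, and such that both ratios are within $\delta^2/2$ of $1$ with probability tending to $1$. We introduce the penalty
\[
\varpi(X)=\delta^{-1}\bigl||Y(X)|/\sqrt{d'}-1\bigr|.
\]

\medskip\noindent\emph{The cells.} Tile $\R^k$ by cubes of side $1/k$, using a grid shifted uniformly at random, independently of everything else. Let $\cG$ be generated by $\cG_W$ and this shift. For a cube $j$, let $\Gamma_j$ be the set of paths such that
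\begin{itemize}
\item during $W$, the path $X^{(2)}$ stays in the cube $j$, at distance at least $r$ from its boundary;
\item $\bigl||U(X)|/\sqrt k-1\bigr|\leq\delta$.
\end{itemize}
For every fixed $A$, uniformly in $\|w\|\leq A$,
\begin{equation}\label{typical}
\P\Bigl(X[w]\in\bigcup_j\Gamma_j\text{ and }\varpi(X[w])\leq\delta\Bigr)\longrightarrow1 .
\end{equation}
Indeed, a shift of bounded norm changes $|U|$ and $|Y|$ by a bounded amount. Moreover, each coordinate of $X^*+w+w_a$ has mean oscillation $O(\sqrt\tau)$ on $W$. Averaging over the grid, the first condition thus fails with probability $O(k^2(\sqrt\tau+r))=O(\tau^{1/10})$.

Now define
\[
M_j=\sup\{h+\Psi(X)-\varpi(X):(h,X)\in\Pi,\ X\in\Gamma_j\},
\]
\[
m_j(y)=\P(M_j>y\mid\cG),\qquad N(y)=\sum_jm_j(y).
\]
By (I), the $M_j$ are independent given $\cG$. By \eqref{typical}, $\max_jM_j-M_\Psi\to0$ in probability. Hence, at every continuity point of $S_\Psi$,
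\begin{equation}\label{product}
\E\prod_j(1-m_j(y))\longrightarrow1-S_\Psi(y).
\end{equation}

Fix such a point $y_0$, and let $j_*$ maximize $m_j(y_0)$. The nonincreasing functions from $\R$ to $[0,\infty]$, with almost everywhere convergence, form a compact metrizable space. We may therefore assume that $(m_{j_*},N-m_{j_*})$ converges in law to a pair $(\bar m,\bar m')$. We set $\bar N=\bar m+\bar m'$. By \eqref{product},
\begin{equation}\label{Nupper}
\E\bigl[1-\e^{-\bar N(y)}\bigr]\leq S_\Psi(y)\quad\text{for a.e.\ }y .
\end{equation}
In particular, $\bar N(y)\to0$ a.s.\ as $y\to\infty$. The next two lemmas are proved in Subsections \ref{secinner} and \ref{secouter}.

\begin{lem}\label{leminner}
Almost surely, $\bar m$ and $\bar m'$ satisfy \eqref{super}.
\end{lem}

Thus Lemma \ref{lemsuper} applies to $\bar m$, $\bar m'$ and $\bar N$. In particular, $\bar N$ is finite and continuous, and $\e^y\bar N(y)$ is nondecreasing.

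\begin{lem}\label{lemouter}
Almost surely, $\lim_{y\to-\infty}\e^y\bar N(y)\geq c_\Psi$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{propmain}]
By the two lemmas, $c_\Psi<\infty$ and $\e^y\bar N(y)\geq c_\Psi$ for all $y$. On the other hand, \eqref{Nupper} and Fatou's lemma give $\E[\lim_{y\to\infty}\e^y\bar N(y)]\leq c_\Psi$. Therefore, almost surely,
\[
\bar N(y)=c_\Psi\e^{-y}\quad\text{for all }y.
\]
As functions of $t=\e^{-y}$, both $\bar m$ and $\bar m'$ are concave, and their sum is linear. So $\bar m$ is affine in $t$. It is bounded by $1$ and tends to $0$ as $t\to0$, so it vanishes. Thus $\max_jm_j(y_0)\to0$ in probability, and \eqref{product} gives $1-S_\Psi(y_0)=\exp(-c_\Psi\e^{-y_0})$. As $c_\Psi$ does not depend on $y_0$, this identity holds for all $y_0$.

It remains to compute $c_\Psi$. When $\Psi=0$, the constant equals $1$ by \eqref{MG}. So, by Corollary \ref{corflat}, $(M,X^*)$ converges to $(G,B)$ in the sense of finite-dimensional marginals, where $G$ is a Gumbel variable independent of $B$. Let $D_a=\{M+L_a(X^*)>y\}$ and $E_a=\{M_{L_a}>y\}$, so that $D_a\subset E_a$. By dominated convergence,
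\[
\lim_{y\to\infty}\e^y\lim\P(D_a)=\E\,\e^{L_a(B)},\qquad\lim_{y\to\infty}\e^y\lim\P\Bigl(\bigcup_aD_a\Bigr)=\E\,\e^{\Psi(B)}.
\]
By Lemma \ref{lemshear}, $M_{L_a}$ has the law of $M+b_a+\|w_a\|^2/2$. Since $\exp(b_a+\|w_a\|^2/2)\to\E\,\e^{L_a(B)}$, the first limit also holds with $E_a$ in place of $D_a$. Hence $\e^y\lim\P(E_a\setminus D_a)\to0$. As $\{M_\Psi>y\}=\bigcup_aE_a$, we conclude that
\[
c_\Psi=\lim_{y\to\infty}\e^yS_\Psi(y)=\E\,\e^{\Psi(B)}.\qedhere
\]
\end{proof}

\subsection{Shearing inside the window}\label{secinner}

\begin{proof}[Proof of Lemma \ref{leminner}]
Fix $u>0$. For a unit vector $\sigma$ of the third block, let $w=ue_\tau\sigma$. This path vanishes outside $W$. Translation by $w$ preserves $\Psi$ and each $\Gamma_j$, and it changes $\varpi$ by at most $\eta=u/(\delta\sqrt{d'})$, which tends to $0$. Let $Y_j$ be the value of $Y$ at the path which attains $M_j$, when $M_j>-\infty$. The conditional form of Lemma \ref{lemshear} gives
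\begin{equation}\label{inner}
m_j(y-\eta)\geq\P\bigl(M_j+u\,\sigma\cdot Y_j-u^2/2>y\bigm|\cG\bigr).
\end{equation}

Let $\lambda=\delta^{-1/2}/2$. Let $R_j$ be the event that $h+\Psi(X)>\lambda$ for some point with $X\in\Gamma_j$, and set $\rho_j=\P(R_j\mid\cG)$. By conditional independence and tightness of $M_\Psi$,
\[
\sum_j\rho_j\leq-\log\P(M_\Psi\leq\lambda\mid\cG)\longrightarrow0\quad\text{in probability}.
\]
On $R_j^c\cap\{M_j>-\lambda\}$, the path which attains $M_j$ has penalty at most $2\lambda$. So $|Y_j|/\sqrt{d'}$ is within $\sqrt\delta$ of $1$. We average \eqref{inner} over $\sigma$ and apply (S). For every fixed $A$, uniformly in $j$ and in $|y|\leq A$, we obtain
\[
m_j(y-\eta)\geq(1-o(1))\int_{-A}^Am_j(y+u^2/2-ux)\varphi(x)\dd x-\rho_j .
\]
We take $j=j_*$, or we sum over $j\neq j_*$. In both cases we pass to the limit, using Skorokhod's representation theorem and Fatou's lemma. Letting $A\to\infty$ gives \eqref{super}.
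\end{proof}

\subsection{Shearing the whole polymer}\label{secouter}

\begin{proof}[Proof of Lemma \ref{lemouter}]
Fix a continuity point $y$ of $S_\Psi$ and a large $u$. For a unit vector $\sigma$ of the second block, let $w_\sigma=ue_0\sigma$ and
\[
E_\sigma=\Bigl\{\max_\Pi\bigl(h+\Psi(X)+u\,\sigma\cdot U(X)-u^2/2\bigr)>y\Bigr\}.
\]
Translation by $w_\sigma$ preserves $\Psi$. So, by Lemma \ref{lemshear}, $\P(E_\sigma)=\P(M_\Psi>y)$, and the maximizing path $X[w_\sigma]$ has the law of $X[0]+w_\sigma$. By Lemma \ref{lemmoments}, for every unit vector $v$ of the second block,
\begin{equation}\label{supbound}
\E\max_t|v\cdot X[0]_t|^2\leq C.
\end{equation}
Let $\Xi=\int\P(E_\sigma\mid\cG)\,\dd\sigma$, where $\dd\sigma$ is the uniform probability on the sphere of $\R^k$. Then $\E\,\Xi\to S_\Psi(y)$. We show that $\Xi$ is concentrated, and then we bound it in terms of $N$.

\medskip\noindent\emph{Concentration.} Suppose that $|\sigma-\sigma'|\geq1$ and set $v=(\sigma-\sigma')/|\sigma-\sigma'|$. Then $v\cdot\sigma=-v\cdot\sigma'\geq1/2$. For $n$ large, we have $e_0\geq1/2$ on the whole of $\T_n$. By \eqref{supbound}, the path $X[w_\sigma]$ stays in the half-space $\{v\cdot x\geq1\}$ at all times, except with probability $C/u^2$.

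Let $\widetilde E_\sigma$ be defined like $E_\sigma$, using only the paths which stay in this half-space. Then $\widetilde E_\sigma\subset E_\sigma$ and $\P(E_\sigma\setminus\widetilde E_\sigma)\leq C/u^2$. Moreover, $\P(\widetilde E_\sigma\mid\cG)$ depends only on the environment in the half-space. The same holds for $\sigma'$ and $\{v\cdot x\leq-1\}$, and the two environments are independent. Hence the covariance of $\P(E_\sigma\mid\cG)$ and $\P(E_{\sigma'}\mid\cG)$ is at most $C/u^2$. Since $k\to\infty$, the measure of the pairs with $|\sigma-\sigma'|<1$ tends to $0$. Therefore
\begin{equation}\label{varXi}
\limsup\Var\Xi\leq C/u^2.
\end{equation}

\medskip\noindent\emph{Union bound over the cells.} For each nonempty $\Gamma_j$, let $U_j$ be one of the values of $U$ on $\Gamma_j$. Then $|U-U_j|\leq k^{-1/2}$ on $\Gamma_j$. By \eqref{typical} and \eqref{supbound}, outside an event of probability $C/u^2+o(1)$, the path $X[w_\sigma]$ has penalty at most $\delta$ and lies in some $\Gamma_j$ with $|\sigma\cdot U_j-u|\leq u/4$. If moreover $E_\sigma$ holds, then
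\[
M_j>y+u^2/2-u\,\sigma\cdot U_j-\eta',\qquad\text{where }\eta'=\delta+uk^{-1/2}\to0 .
\]
We sum over $j$, average over $\sigma$, and apply (S) to the vectors $U_j$. This gives
\begin{equation}\label{Xibound}
\Xi\leq(1+o(1))\int_{3u/4}^{5u/4}N(y+u^2/2-ux-\eta')\varphi(x)\dd x+R,
\end{equation}
where $R\geq0$ and $\limsup\E R\leq C/u^2$.

\medskip\noindent\emph{Conclusion.} The integral in \eqref{Xibound} converges in law to $\int_{3u/4}^{5u/4}\bar N(y+u^2/2-ux)\varphi(x)\dd x$. Here the argument of $\bar N$ is at most $y_u:=y-u^2/4$. Since $s\mapsto\e^s\bar N(s)$ is nondecreasing, this limit is at most
\[
\e^{y_u}\bar N(y_u)\int_\R\e^{-y-u^2/2+ux}\varphi(x)\dd x=\e^{-y}\,\e^{y_u}\bar N(y_u).
\]
By \eqref{varXi} and \eqref{Xibound}, for every $\eps\in(0,1)$,
\[
\P\bigl(\e^{y_u}\bar N(y_u)<\e^y(S_\Psi(y)-\eps)\bigr)\leq\frac C{\eps^2u^2}.
\]
We let $u\to\infty$ and then $\eps\to0$. We get $\lim_{s\to-\infty}\e^s\bar N(s)\geq\e^yS_\Psi(y)$ a.s. Taking the supremum over a countable dense set of continuity points $y$ proves the lemma.
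\end{proof}

\end{document}
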